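# The Gromov–Lawson extension theorem for arbitrary bundles of cobordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be a cobordism of dimension at least 7 that is 2-connected relative to its outgoing boundary. We prove that, in every smooth $W$-bundle over every compact manifold, each fibrewise metric of positive scalar curvature on the incoming boundary extends over the bundle as a product near the boundary. Earlier theorems assumed an admissible fibrewise generalised Morse function, or bounded the dimension of the base. The proof combines a handle trading theorem for any number of parameters with a Gromov–Lawson construction for degenerate critical points.

## 1. Introduction

Let $W$ be a compact smooth $d$-manifold with $\partial W=X_0\sqcup X_1$, where $X_0$ may be empty. A *$W$-bundle* is a smooth bundle $E\to B$ with fibre $W$ and structure group $\mathrm{Diff}(W;X_0,X_1)$ over a compact manifold, possibly with boundary. Its boundary bundles are $E_0$ and $E_1$.

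Write *psc* for positive scalar curvature. A smooth fibrewise psc metric $g_0$ on $E_0$ *extends* if it is the restriction of a smooth fibrewise psc metric on $E$ that is a product in fibrewise collars of $E_0$ and $E_1$.

The *coindex* of a critical point is the number of positive eigenvalues of its Hessian. Let $\mathcal F_q(W)$ be the space, with the $C^\infty$ topology, of smooth functions $f\colon W\to[0,1]$ such that $f^{-1}(i)=X_i$ for $i=0,1$ and every critical point is interior and has coindex at least $q$. Critical points may be degenerate. The space $\mathcal F_0$ is convex and nonempty, and each $\mathcal F_q$ is open in it.

### Previous results

When $B$ is a point, $g_0$ extends if $d\ge6$ and $(W,X_1)$ is 2-connected, by Gromov–Lawson [GL], Schoen–Yau [SY] and Gajer [Ga]. For bundles the following was known.

* Botvinnik, Hanke, Schick and Walsh [BHSW] extend $g_0$ when $E$ carries a fibrewise Morse function with coindices at least 3.
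* Walsh [W, Theorem 1.4] also allows generically unfolded birth–death points. The function is still a hypothesis.
* Hanke, Schick and Steimle [HSS, Theorem 3.7] obtain the function from 2-connectivity in the range $d\ge 2\dim B+5$, using Igusa's parametrised Morse theory.

The handle trading theorem behind this approach, the Hatcher–Igusa two-index theorem [I, Chapter VI], holds only for a number of parameters bounded in terms of $d$. Beyond that range, Botvinnik and Watanabe [BW] treat particular bundles detected by trivalent graphs. In a related direction, Ebert and Randal-Williams [ERW] show, under a 2-connectivity hypothesis, that the diffeomorphism action on psc metrics factors through a Madsen–Tillmann spectrum. To my knowledge, no general extension theorem without a bound on $\dim B$ was known.

### New results

**Theorem A.** *Let $d\ge7$ and let $(W,X_1)$ be 2-connected. In every $W$-bundle, over a base of any dimension, every fibrewise psc metric on $E_0$ extends.*

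Theorem A follows from the next two theorems.

**Theorem B.** *If $(W,X_1)$ is $q$-connected and $d\ge 2q+3$, then $\mathcal F_{q+1}(W)$ is weakly contractible.*

**Theorem C.** *Let $d\geq3$. Let $f\colon E\to[0,1]$ be a smooth function on a $W$-bundle whose restriction $f_b$ to each fibre lies in $\mathcal F_3$ and has finitely many critical points. Then every fibrewise psc metric on $E_0$ extends. The extension can be chosen so that the regular part of every level set of every $f_b$ has psc.*

Theorem C contains Walsh's theorem, and its proof does not use that theorem.

**Corollary D.** *Let $d\geq 7$.*

1. *If $(W,\partial W)$ is 2-connected, for example if $W=D^d$, then every bundle with fibre $W$ over a compact manifold has a fibrewise psc metric that is a product near the boundary.*
2. *If $(W,X_0)$ and $(W,X_1)$ are both 2-connected, then $E_0$ has a fibrewise psc metric if and only if $E_1$ does.*
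3. *Let $(X,g)$ be a closed psc manifold of dimension $d-1$. The map $\phi\mapsto(\phi|_{X\times1})^*g$, from the group of pseudoisotopies of $X$ to the space of psc metrics on $X$, is trivial on all homotopy groups.*

In Theorem A, 2-connectivity cannot be weakened to 1-connectivity, as $W=D^2\times T^{d-2}$ with $X_0=\emptyset$ shows. We do not prove Theorem A for $d=6$. The bound $d\ge7$ is the one that Igusa's theorem already needs for one parameter, as Frenck observed [F].

The proof of Theorem B is a form of Smale's handle trading. The idea of using many local choices simultaneously comes from Galatius and Randal-Williams [GRW]. The neck in Section 4 is a version of the Gromov–Lawson neck.

## 2. Three standard tools

**(T1) Finite critical sets.** For every $N$, the sufficiently high jets of function germs with a non-isolated critical point lie in an algebraic set of codimension greater than $N$ (Tougeron [T]). Hence, by Thom's transversality theorem, a compact smooth family of functions with no boundary critical points has arbitrarily small perturbations in which every function has finitely many critical points. The perturbation can be supported near the fibrewise critical set.

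**(T2) Regularised maximum.** Fix a smooth even function $\mu$ with $\mu(t)=|t|$ for $|t|\ge1$ and $\mu''>0$ on $(-1,1)$. Put
$$M_\varepsilon(a,b)=\tfrac12\bigl(a+b+\varepsilon\mu((a-b)/\varepsilon)\bigr).$$
Then $\max\le M_\varepsilon\le\max+\varepsilon$, and $M_\varepsilon=\max$ when $|a-b|\ge\varepsilon$. For $M=M_\varepsilon(F_1,F_2)$ and any connection,
$$
\begin{aligned}
dM&=s\,dF_1+(1-s)\,dF_2,\\
\nabla^2M&=s\nabla^2F_1+(1-s)\nabla^2F_2+c\,(dF_1-dF_2)^2,
\end{aligned}\tag{2.1}
$$
where $s=(1+\mu')/2\in[0,1]$ and $c=\mu''/(2\varepsilon)\ge0$. Along a sequence with $\varepsilon_i\to0$ and $s_i\to s\in(0,1)$, we have $c_i\to\infty$.

**(T3) Logarithmic cut-off** (compare [BH]). There are smooth functions $\psi_\varepsilon(y)\ge0$, supported in $|y|\le\varepsilon$ and equal to $|y|^2$ near $0$, with the following property. For each fixed compactly supported smooth $\zeta(x,y)\ge0$, as $\varepsilon\to0$,
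$$\zeta\psi_\varepsilon\to0\ \text{ in }C^1,\qquad \nabla^2(\zeta\psi_\varepsilon)\ge-o(1),\qquad y\cdot\partial_y(\zeta\psi_\varepsilon)\ge-o(1)|y|^2 .$$
Indeed, take $\psi_\varepsilon=\sigma(|y|)|y|^2$, where $0\le\sigma\le1$ varies so slowly in $\log r$ that $|r\sigma'|+|r^2\sigma''|\le\varepsilon$. Then $\nabla^2(\zeta\psi_\varepsilon)=2\zeta\sigma|dy|^2+O(\varepsilon)$, and the other two assertions are immediate. The estimates are uniform in compact families.

## 3. Proof of Theorem B

Assume that $(W,X_1)$ is $q$-connected and $d\ge2q+3$.

**Proposition 3.1.** *Let $f_b\in\mathcal F_q$, $b\in D^k$, $k\geq0$, be a smooth family with finite critical sets, such that $f_b\in\mathcal F_{q+1}$ for $b\in\partial D^k$. Then there is a smooth family in $\mathcal F_{q+1}$ that agrees with $f$ over $\partial D^k$.*

This implies Theorem B by induction on $q$. If $\mathcal F_q$ is weakly contractible, a map $\partial D^k\to\mathcal F_{q+1}$ extends to $D^k\to\mathcal F_q$. By openness, smoothing and applying (T1) change the boundary map only by a homotopy in $\mathcal F_{q+1}$. The proposition then fills it in.

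We now prove the proposition. Let $B$ be the interior of $D^k$, and fix a Riemannian metric on $W$. Call a critical point *bad* if its coindex is at most $q$. The bad points of $f$ form a compact set $Z\subset B\times W$ with finite fibres $Z_b$. For any smooth family $u_b\colon W\to\mathbb R$, $b\in D^k$, define the compact set
$$\Gamma(u)=\{(b,w,u_b(w)) : w\text{ is a bad point of }u_b\}.$$

We cover $Z$ by an ordered list of boxes and remove the bad points one box at a time.

### 3.1. Boxes

Put $l=d-q-1$. Consider a subset $N\subset\operatorname{int}W$ with coordinates $(x,z,n)$, defined near $N$, in which
$$N=D^q\times[-1,4]\times D^l .$$
We use the following subsets of $N$:
$$P=\{z\le1\},\quad P'=\{z\ge3\},\quad R=\{|x|=1\}\cup\{z=4\},\quad C=\{z\ge\tfrac12,\ n=0\}.$$
A function is *$x$-convex* if its matrix of second $x$-derivatives is positive definite. For $q=0$ this condition is empty.

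A *box* consists of such an $N$, a compact set $K\subset B$, an open set $\omega\subset\{|x|,|z|,|n|<\frac14\}$, and numbers $c_1<c_2$, such that:

* **(B1)** for $b\in K$, the function $f_b$ is $x$-convex on $P\cup P'$, and $f_b>c_2$ on $R$;
* **(B2)** for $b\in K$, we have $Z_b\cap N\subset\omega$, and $f_b<c_1$ on $\omega$;
* **(B3)** the Riemannian Hessian $\nabla^2z$ is positive definite on $\omega$.

A family $u$ *fits* the box if (B1) holds with $u$ in place of $f$.

A box $\beta$ *follows* a box $\alpha$ if $K_\alpha\cap K_\beta=\emptyset$, or if both of the following hold:

* **(F1)** $N_\beta\cap C_\alpha=\emptyset$ and $P'_\beta\cap N_\alpha=\emptyset$;
* **(F2)** either $P_\beta\cap N_\alpha=\emptyset$, or $P_\beta\subset\omega_\alpha$ and $z_\alpha$ is $x_\beta$-convex on $P_\beta$.

All these conditions survive shrinking the sets $K$.

**Lemma 3.2.** *Given $(b,p)\in Z$ and a finite set $\mathcal A$ of boxes, there is a box that follows every member of $\mathcal A$ and satisfies $(b,p)\in\operatorname{int}K\times\omega$.*

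*Proof.* We shall take $K$ small, so we may discard the $\alpha\in\mathcal A$ with $b\notin K_\alpha$. For each remaining $\alpha$, (B2) gives $p\in\omega_\alpha$ or $p\notin N_\alpha$. In both cases $p\notin C_\alpha$.

*The end at $p$.* Choose normal coordinates $(x,z_0,n)$ at $p$ such that the Hessian of $f_b$ is positive definite on the $x$-directions. By (B3), each $z_\alpha$ with $p\in\omega_\alpha$ is also $x$-convex at $p$. Replace $z_0$ by
$$z=z_0+\varepsilon(|x|^2+z_0^2+|n|^2).$$
For small $\varepsilon>0$, these finitely many functions remain $x$-convex at $p$, and now $\nabla^2z>0$ at $p$.

Rescale $x$, and then $z$ and $n$, so that $P=D^q\times[-1,1]\times D^l$ is small. We can thus arrange that $P$ satisfies (F2), that it misses $Z_b\setminus\{p\}$ and every $C_\alpha$, and that $f_b$ is $x$-convex on $P$. Since $p$ is a critical point, we can also arrange that $f_b>f_b(p)$ on $P\cap\{|x|=1\}$.

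*The other end.* Let $c>f_b(p)$ be a regular value smaller than all values of $f_b$ on $P\cap\{|x|=1\}$. A small Morse perturbation of $-f_b$ builds $\{f_b\ge c\}$ from $X_1$ with handles of index at least $q$. Hence $(\{f_b\geq c\},X_1)$ is $(q-1)$-connected.

The boundary of the disc $D^q\times\{1\}\times\{0\}$ can therefore be deformed into $X_1$ within $\{f_b\geq c\}$. Since $(W,X_1)$ is $q$-connected, the disc can then be deformed into $X_1$ relative to its boundary, and contracted there. So the disc contracts to an interior point $p'$ close to $X_1$, while its boundary stays in $\{f_b>f_b(p)\}$.

Choose $p'$ so close to $X_1$ that it is regular, has $f_b(p')>f_b(p)$, and lies outside $P$ and every $N_\alpha$. Near $p'$ there are coordinates with $f_b=f_b(p')+z'+|x|^2$. They give a small embedding of $D^q\times[3,4]$ on which $f_b$ is $x$-convex and greater than $f_b(p)$.

*Joining the ends.* The contraction extends the embeddings of $D^q\times[-1,1]$ and $D^q\times[3,4]$ to a map $D^q\times[-1,4]\to\operatorname{int}W$ that takes $\{|x|=1\}$ into $\{f_b>f_b(p)\}$. Since $2(q+1)<d$, general position relative to the two ends makes this map an embedding that misses $Z_b\setminus\{p\}$ and every $C_\alpha$.

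Extend the coordinates on $P$ to a tubular neighbourhood of this disc. This is possible because the disc retracts onto its first end. Make the tube thin by rescaling $n$. Then (F1) holds, $Z_b\cap N=\{p\}$, $f_b$ is $x$-convex on $P\cup P'$, and $\min_Rf_b>f_b(p)$.

Choose $f_b(p)<c_1<c_2<\min_Rf_b$. Take $\omega$ to be a small neighbourhood of $p$, and finally $K$ a small compact neighbourhood of $b$. Conditions (B1)–(B3) hold by continuity and compactness of $Z$. ∎

A *chain* is a finite sequence of boxes, each following all earlier ones. It *covers* $S\subset B$ if its sets $\operatorname{int}K\times\omega$ cover $Z\cap(S\times W)$. Since $Z$ is compact, a chain covering $S$ also covers a neighbourhood of $S$.

**Lemma 3.3.** *There is a chain covering $B$.*

*Proof.* We show that, for every compact polyhedron $S\subset B$ and every finite set $\mathcal A$ of boxes, some chain covers $S$ and has all its members following all members of $\mathcal A$. This suffices, because the projection of $Z$ lies in a compact polyhedron.

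For $S=\{b\}$, apply Lemma 3.2 successively to the finitely many points of $Z_b$. In general, we induct on $j=\dim S$, starting with $S=\emptyset$.

By the case of a point, $S$ has a triangulation in which each $j$-simplex $\sigma$ is covered by a chain $\mathcal S_\sigma$ following $\mathcal A$. By induction, there is a chain $\mathcal S'$ that follows $\mathcal A\cup\bigcup_\sigma\mathcal S_\sigma$ and covers an open neighbourhood $U$ of the $(j-1)$-skeleton.

The compact sets $\sigma\setminus U$ are disjoint, so they have disjoint compact neighbourhoods. Intersect the sets $K$ in $\mathcal S_\sigma$ with the neighbourhood belonging to $\sigma$. Boxes from different $\mathcal S_\sigma$ now follow each other trivially. List all the $\mathcal S_\sigma$, and then $\mathcal S'$. ∎

General position has been applied only to finitely many fixed discs in $W$, never to a family of discs. This is why no bound on $k$ appears.

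### 3.2. Removing the bad points in one box

**Lemma 3.4.** *Suppose that $u$ fits a box $\alpha=(N,K,\omega,c_1,c_2)$ and finitely many boxes $\beta$ that follow $\alpha$. Let $L\subset\operatorname{int}K$ be compact, and put*
$$O_\alpha=\operatorname{int}L\times\omega\times(-\infty,c_1).$$
*Let $O$ be an open set with $\Gamma(u)\subset O_\alpha\cup O$. Then there is a smooth family $u'$, equal to $u$ outside a compact subset of $B\times\operatorname{int}W$, that fits all the $\beta$ and has $\Gamma(u')\subset O$.*

*Proof.* Choose a compact neighbourhood $L'\subset\operatorname{int}K$ of $L$. The changes in Steps 1 and 2 are supported over $K$, in a neighbourhood of $C$ that misses every $N_\beta$ with $K_\beta\cap K\ne\emptyset$. Such a neighbourhood exists by (F1).

*Step 1: convexity normal to $C$.* Let $\zeta\ge0$ be a cut-off equal to 1 near $L'\times C$, and put
$$u^1=u+A\zeta\psi_\varepsilon(n).$$
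Choose $A$ so large that $\partial_n^2u^1=\partial_n^2u+2A\,\mathrm{Id}$ is positive definite on $L'\times C$.

By (T3), any limit of bad points of $u^1$ as $\varepsilon\to0$ is a bad point of $u$. So for small $\varepsilon$ we have $\Gamma(u^1)\subset O_\alpha\cup O$, and, again by (T3), $u^1$ fits $\alpha$. Fix such an $\varepsilon$. Let $V$ be a small open neighbourhood of $L'\times C$ on which $\partial_n^2u^1>0$.

*Step 2: $x$-convexity along $C$.* Choose $A'>0$ with $\partial_x^2u^1+2A'\,\mathrm{Id}>0$ on $K\times N$. Put
$$u^2=u^1-A'\,\tau(b)\,\sigma(z)\,\gamma(x)\,\varphi(|n|),$$
where the four factors are smooth and nonnegative, their product has compact support in $V$, and:

* $\tau\le1$, and $\tau=1$ on $L'$;
* $\sigma\le1$ is supported in $(\frac12,4)$, and $\sigma=1$ on $[1,3]$;
* $\gamma=1+\varepsilon'-|x|^2$ on $D^q$;
* $\varphi$ is nonincreasing, and $\varphi=1$ on $[0,\rho]$ for some $\rho\in(0,1)$.

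Take $\varepsilon'>0$ so small that $u^2>c_2$ on $K\times R$. For $b\in L'$, the function $u_b^2$ is $x$-convex on $P\cup P'\cup\{|n|\le\rho\}$.

On $V$, the coordinate Hessian of $u^2$ is positive definite on the $n$-directions orthogonal to $n$. Indeed, the new term contributes $-A'\tau\sigma\gamma\,\varphi'(|n|)/|n|\ge0$ in those directions. Every critical point in $V$ therefore has coindex at least
$$l-1=d-q-2\ge q+1.$$
Hence $\Gamma(u^2)\subset\Gamma(u^1)$.

*Step 3: covering the bad points.* On $N$ define
$$G=\ell(z)-\Lambda\,\theta\bigl(|n|/\varrho(z)\bigr),$$
with smooth functions chosen as follows:

* $\ell'>0$, $\ell(-1)<\min u^2$, and on $[-\frac12,4]$ the function $\ell$ is affine with values in $(c_1,c_2)$;
* $0<\varrho\le1$, with $\varrho=1$ for $z\le\frac12$ and $\varrho=\rho$ for $z\ge1$;
* $\theta=0$ on $[0,\frac12]$, and $\theta'>0$ on $(\frac12,\infty)$.

Take $\Lambda>0$ so large that $G<\min u^2$ wherever $|n|\ge\varrho(z)$.

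The function $G$ is independent of $x$. It has no critical points, because $\partial_nG\ne0$ where $\theta'>0$, and $dG=\ell'\,dz$ elsewhere. On $\omega$ it is an increasing affine function of $z$ and exceeds $c_1$.

Choose a smooth $T(b)\ge0$ that vanishes on $L$ and is so large outside $\operatorname{int}L'$ that $G-T<u^2$ there. The set $\{G-T\ge u^2\}$ is then a compact subset of $\operatorname{int}L'\times\operatorname{int}N$, and $u^2$ is $x$-convex on it. For small $\varepsilon$, the function
$$u'=M_\varepsilon(u^2,\,G-T)$$
therefore extends smoothly by $u^2$ outside $L'\times N$.

The family $u'$ fits each $\beta$. We have $u'\ge u^2$, and by (F1) nothing changes on $K_\beta\times P'_\beta$. On $K_\beta\times P_\beta$, convexity in $x_\beta$ is preserved by (F2) and (2.1).

It remains to show that $\Gamma(u')\subset O$ for small $\varepsilon$. Otherwise, take $\varepsilon_i\to0$ and bad points $(b_i,w_i)\to(b,w)$ whose triples lie outside $O$. We may assume that the weights $s_i$ of $u^2$ in (2.1) converge to some $s$, where $s_i=1$ outside $L'\times N$. In the limit,
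$$s\,du^2_b+(1-s)\,dG=0\quad\text{at }w.$$
Since $dG\neq0$, we have $s>0$.

If $s=1$, then (2.1) shows that $w$ is a bad point of $u^2_b$. The limiting triple is $(b,w,u_b^2(w))$. It lies outside $O$, so it lies in $O_\alpha$. But then $u_b^2(w)<c_1<G(w)-T(b)$, which forces $s=0$. This is a contradiction.

If $0<s<1$, then $u^2=G-T$ at $(b,w)$. In coordinates, the form
$$H=s\operatorname{Hess}u_b^2+(1-s)\operatorname{Hess}G$$
is therefore positive definite on the $x$-directions. The covector $du_b^2-dG=-dG/s$ is nonzero and vanishes on those directions. For large $c$, the form $H+c(du_b^2-dG)^2$ is thus positive definite on a subspace of dimension $q+1$. Since $c_i\to\infty$, the points $w_i$ are not bad for large $i$. This is again a contradiction. ∎

*Proof of Proposition 3.1.* Take a chain $\alpha_1,\dots,\alpha_r$ covering $B$. Choose compact sets $L_j\subset\operatorname{int}K_j$ such that the sets $\operatorname{int}L_j\times\omega_j$ still cover $Z$. By (B2), $\Gamma(f)\subset\bigcup_jO_{\alpha_j}$.

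Apply Lemma 3.4 successively, with $O=\bigcup_{i>j}O_{\alpha_i}$ at the $j$-th step. The final family $u$ has no bad points. It equals $f$ near $\partial D^k\times W$ and near $D^k\times\partial W$.

It remains to restore the range $[0,1]$. Choose thin collars of $\partial W$ on which every $u_b$ equals $f_b$ and has nonzero derivative along the collar lines. Choose a smooth $h\colon W\to[0,1]$ that equals $i$ on $X_i$, equals $\frac12$ outside the collars, and is monotone along the collar lines. Replace $u_b$ by
$$(1-\lambda(b))u_b+\lambda(b)h,$$
where $\lambda\colon D^k\to[0,1)$ is smooth, vanishes on $\partial D^k$, and is close to 1 wherever $u_b\ne f_b$. The critical points and their coindices are unchanged, and the new family lies in $\mathcal F_{q+1}$. ∎

## 4. Proof of Theorem C

We first construct a metric in which all level sets have psc. We then stretch it in the direction of $df$. Notation in this section is independent of Section 3.

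### 4.1. Good jets

For a symmetric form $A$ on a Euclidean space, let $|A|$ be its Frobenius norm, and put
$$Q(A)=(\operatorname{tr}A)^2-|A|^2,\qquad \mathcal C=\{A:\operatorname{tr}A>|A|\}.$$
The cone $\mathcal C$ is open and convex. It contains the positive semidefinite forms of rank at least 2, and its closure contains all positive semidefinite forms. By the reverse triangle inequality in Minkowski space, applied to $(\operatorname{tr}A,A)$, the function $\sqrt Q$ is concave and superadditive on $\overline{\mathcal C}$.

At a point of a Riemannian manifold, let $\xi\ne0$ be a covector with unit dual vector $\nu$, and let $H$ be a symmetric form. Put
$$S(\xi,H)=\operatorname{scal}-2\operatorname{Ric}(\nu,\nu)+\frac{Q(H|_{\ker\xi})}{|\xi|^2}.$$
By the Gauss equation, $S(dF,\nabla^2F)$ is the scalar curvature of the level set of $F$.

Call $(\xi,H)$ *good* if $H|_{\ker\xi}\in\mathcal C$ and $S(\xi,H)>0$. A function $F$ is *good* at a point if $(dF,\nabla^2F)$ is good there. Call $H$ *strongly positive* if its restriction to every hyperplane lies in $\mathcal C$. The following facts are immediate.

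* **(G1)** Goodness is an open condition. It is preserved by adding to $H$ a form whose restriction to $\ker\xi$ lies in $\overline{\mathcal C}$.
* **(G2)** If $H$ is strongly positive, then $(\xi,H')$ is good for all small $\xi\neq0$ and all $H'$ near $H$. This is uniform on compact sets of points, metrics and forms.

**Lemma 4.1.** *Let $(\xi_1,H_1)$ and $(\xi_2,H_2)$ be good, with $\xi_1$ and $\xi_2$ positive on a common vector. For $0<s<1$, put $\xi=s\xi_1+(1-s)\xi_2$ and $H=sH_1+(1-s)H_2$. Then $(\xi,H+c(\xi_1-\xi_2)^2)$ is good for all large $c$.*

*Proof.* If the $\xi_i$ are proportional, then $H/|\xi|$ is a convex combination of the $H_i/|\xi_i|$. The claim follows from concavity of $\sqrt Q$.

Otherwise put $L=\ker\xi_1\cap\ker\xi_2$. A form in $\mathcal C$ has positive trace on every hyperplane, so $\operatorname{tr}H|_L>0$. The restriction of $\xi_1-\xi_2$ to $\ker\xi$ has kernel $L$ and some norm $a>0$. On $\ker\xi$, adding $c(\xi_1-\xi_2)^2$ increases the trace by $ca^2$ and increases $Q$ by $2ca^2\operatorname{tr}H|_L$. Both tend to infinity with $c$. ∎

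### 4.2. Adapted metrics

Call two metrics *$\eta$-close* if $\exp(-\eta)g'<g<\exp(\eta)g'$. We fix a small $\eta>0$ that depends only on $d$. Its smallness is used here and in Step 3 below.

There is a continuous fibrewise metric $m$ on $E$ such that, at every fibrewise critical point, the Hessian of $f_b$ has all its eigenvalues in $[-\eta,2]$, and at least three of them equal 2. To construct it, take any fibrewise metric $m_0$, and let $A$ be the fibrewise Hessian endomorphism of $f$. By compactness, the third largest eigenvalue of $A$ is at least some $c>0$ on the critical set. Put
$$m=m_0(\mu_0(A)\,\cdot\,,\cdot),\qquad \mu_0(\lambda)=\max\{\lambda/2,\ c/2,\ -\lambda/\eta\}.$$

The forms with eigenvalues in $[0,2]$, three of which equal 2, make up a compact set of strongly positive forms. So, for small $\eta$, each critical Hessian is strongly positive in every metric that is $\eta$-close to $m$.

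A metric on the fibre $E_b$ is *adapted at level $t$* if the regular part of $f_b^{-1}(t)$ has psc, and the metric is $\eta$-close to $m$ at the critical points of that level. By (G2) and compactness, this is an open condition on $b$, $t$ and the metric.

The next lemma is the geometric step. The essential point is that $\delta$ does not depend on the metrics.

**Lemma 4.2.** *For each $(b_0,t_0)\in B\times(0,1)$ there are a neighbourhood $U$ of $b_0$ and a number $\delta>0$ with the following property. Let $K\subset U$ be compact, let $\tau\colon K\to[t_0-\delta,t_0+\delta]$ be continuous, and let $g_b$ be a continuous family of metrics adapted at the levels $\tau(b)$. Then there is a continuous family $g_{b,v}$, $v\in[0,\delta]$, adapted at the levels $\tau(b)+v$, with $g_{b,0}=g_b$.*

*Proof.*

*Choice of $U$ and $\delta$.* Let $p$ be one of the finitely many critical points of $f_{b_0}$ at level $t_0$. Apply the Morse lemma with parameters in three eigendirections of eigenvalue 2. It gives coordinates $(x,y)\in\mathbb R^{d-3}\times\mathbb R^3$, depending on $b$, with
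$$f_b=u_b(x)+|y|^2 ,$$
whose Euclidean metric $e$ equals $m$ at $(b_0,p)$.

Let $\Omega$ be the disjoint union, over these points $p$, of small sets $\{|x|,|y|\le a\}$. Choose them to contain no other critical point of $f_{b_0}$, and so that $e$ is $\eta$-close to $m$ on $\Omega$ for $b$ near $b_0$.

Put $\chi=\chi_0(|x|)\chi_0(|y|)$, extended by zero, where $\chi_0$ is smooth, nonincreasing, equal to 1 near 0, and supported in $[0,a)$. Put
$$Y=\{y=0\}\subset\Omega,\qquad Y_0=Y\cap\operatorname{supp}\chi .$$
Choose $U$ and $\delta$ so small that $[t_0-3\delta,t_0+3\delta]\subset(0,1)$ and, for $b\in U$, the following points lie in the interior of $\{\chi=1\}$:

* all critical points of $f_b$ with value in $[t_0-3\delta,t_0+3\delta]$;
* all critical points of $(f_b-v\chi)|_Y$, for $v\in[0,\delta]$.

Now let $K$, $\tau$ and $g$ be given. We suppress $b$. All constructions are continuous in $b$, and all constants are chosen uniformly on $K$. Put $F=f_b-\tau(b)$ and $X=F^{-1}(0)$. Let $\Sigma\subset Y_0$ be the set of critical points of $F$ in $\Omega$.

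*Step 1: preparing the metric.* We arrange the following three properties.

1. The metric $g$ is $\eta$-close to $m$ on $\Sigma$.
2. It is $2\eta$-close to $e$ on a neighbourhood $O$ of $\Sigma$, and on $Y_0\setminus O$ the $g$-gradient of $F$ is tangent to $Y$.
3. The function $F$ is good on $X\setminus\Sigma$.

For (1), interpolate away from $X$ to a smooth metric $\eta$-close to $m$. Then choose a small $O$ such that $g$ is $2\eta$-close to $e$ on $\overline O$.

For (2), let $g'$ be the metric on $\Omega\setminus\Sigma$ that agrees with $g$ on $\ker dF$ and has the Euclidean unit normal of $\ker dF$ as its unit normal. It is $2\eta$-close to $e$ wherever $g$ is. Along $Y$, the $g'$-gradient of $F$ is tangent to $Y$. Interpolate from $g$ to $g'$ with a cut-off that is compactly supported in $\operatorname{int}\Omega\setminus\Sigma$ and equals 1 on $Y_0\setminus O$.

For (3), multiply $g$ by $\exp(2\theta(F))$, where $\theta(0)=0$, $\theta'(0)$ is large, and $\sup|\theta|$ is small enough to preserve (1) and (2). On $X$ this adds $\theta'(0)|dF|^2g$ to $\nabla^2F|_{\ker dF}$. This form already lies in $\mathcal C$ near $X\cap\Sigma$, and a large $\theta'(0)$ puts it in $\mathcal C$ on the compact remainder of $X$.

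These changes preserve the induced metric on $X\setminus\Sigma$ and the value of $g$ on $X\cap\Sigma$. Hence the straight line from the old metric to the new one consists of metrics adapted at level $\tau$. From now on $g$ is fixed.

*Step 2: convexity along $Y$.* By (1) and (G2), $\Sigma$ has an open neighbourhood $O'\subset\{\chi=1\}$ such that $F$ is good on $O'\setminus\Sigma$. Let $\zeta\geq0$ be compactly supported in $\operatorname{int}\Omega\setminus\Sigma$ and equal to 1 on $Y_0\setminus O'$. Put
$$F^s=F+sA\zeta\psi_\varepsilon(y),\qquad s\in[0,1].$$
Along $Y$, passing from $F$ to $F^1$ preserves the differential and adds $2A\zeta|dy|^2$ to the Hessian. The form $|dy|^2$ is strongly positive in any metric, because it is positive semidefinite of rank 3. So, for large $A$, the function $F^1-v\chi$ is good on $Y_0\setminus\Sigma$ for all $v\in[0,\delta]$.

By (3), (T3) and (G1), we can next choose $\varepsilon$ so that each $F^s$ is good on its zero set outside $\Sigma$, and $y\cdot\partial_yF^s>0$ on $\Omega\setminus Y$.

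Let $N_x$ be the $g$-normal space of $Y$ at $(x,0)$. Let $r(x,y)$ be the length of the orthogonal projection of the vector $(0,y)$ to $N_x$. Put
$$T=\{(x,y):(x,0)\in Y_0,\ r\le\rho\}.$$
There are $\rho,\kappa>0$ such that, for all $v\in[0,\delta]$:

4. $F^1-v\chi$ is good on $T\setminus\Sigma$;
5. $F^1-v\chi$ is good at each point outside $\Sigma$ where $|F^1|\le\kappa$ and $v\chi\le\kappa$.

Near $\Sigma$ both statements hold because $F^1-v\chi=F-v$ there. Elsewhere they follow from openness and compactness. For (5), note that the 2-jet of $v\chi$ vanishes wherever $v\chi$ does.

*Step 3: the neck.* We claim that, after decreasing $\rho$, there is a smooth nonincreasing function $\varphi\colon(0,\infty)\to[0,\infty)$ such that $\varphi=0$ near $[\rho,\infty)$, $\varphi(r)\to\infty$ as $r\to0$, and $F^1-\varphi(r)$ is good on $T\setminus Y$.

Put $k=-\varphi'$ and, where $k>0$, put $\beta=-rk'/k$. The differential and Hessian of $F^1-\varphi(r)$ are
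$$\xi=dF^1+k\,dr,\qquad H=\nabla^2F^1+\frac krJ,\qquad\text{where}\quad J=r\nabla^2r-\beta\,dr^2 .$$
Let $k_1=2\sup|dF^1|$. We first show that, for small $\rho$, the pair $(\xi,H)$ is good whenever $k>0$ and
$$\beta=\tfrac14,\qquad\text{or}\qquad 0\le\beta\le1\ \text{ and }\ k\ge k_1. \tag{4.1}$$
Below, constants in $O(\eta)$ depend only on $d$. Constants in $O(r)$ may depend on $g$ and $F^1$, but not on $\varphi$.

Identify the tangent spaces at $(x,y)$ and $(x,0)$ using the coordinates. Let $n\in N_x$ be the normalised projection of $(0,y)$, and let $L=N_x\cap n^\perp$, a 2-plane. Write $\Pi_L$ for the form given by orthogonal projection to $L$. Since $r^2$ is quadratic in $y$,
$$dr=n^\flat+O(r),\qquad r\nabla^2r=\tfrac12\nabla^2r^2-dr^2=\Pi_L+O(r).$$
For small $\rho$ we also have
$$\bigl|dF^1|_L\bigr|\le O(\eta)|dF^1|,\qquad dF^1(n)\ge-O(\eta)|dF^1|. \tag{4.2}$$
Indeed, near $\Sigma$ we have $dF^1=du+2y\cdot dy$. So (4.2) holds there with no error for the metric $e$, and $g$ is $2\eta$-close to $e$. Away from $\Sigma$, the norm $|dF^1|$ is bounded below, $dF^1=du+O(r)$, and (2) gives $|du|_{N_x}|\le O(\eta)|du|$.

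It follows that
$$|\xi|^2\ge\tfrac12(|dF^1|^2+k^2),\qquad \bigl|\xi|_L\bigr|\le(O(\eta)+O(r))|\xi|.$$
Thus $\ker\xi$ makes an angle $O(\eta)+O(r)$ with a hyperplane containing $L$.

On $\ker\xi$ we have $k\,dr=-dF^1$. Either alternative in (4.1) therefore gives $\beta\,|dr|_{\ker\xi}|^2\le\frac13$. Up to an error $O(\eta)+O(r)$, the form $J|_{\ker\xi}$ consequently has two eigenvalues equal to 1, at most one eigenvalue $-\beta'\in[-\frac13,0)$, and all other eigenvalues zero. Such a model form has positive trace and $Q\ge\frac23$. So, for small $\eta$ and $\rho$,
$$J|_{\ker\xi}\in\mathcal C,\qquad Q(J|_{\ker\xi})\ge\tfrac12,\qquad \bigl|J|_{\ker\xi}\bigr|\le2. \tag{4.3}$$

By (4), (G1) and (G2), there is $k_0>0$ such that $(\xi,\nabla^2F^1)$ is good whenever $k\le k_0$. The same $k_0$ works after decreasing $\rho$. For $k\le k_0$, the pair $(\xi,H)$ is therefore good by (4.3) and (G1).

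For $k\ge k_0$, we have $|\xi|\le C_1k$ and $H=(k/r)(J+O(r))$. By (4.3), for small $\rho$,
$$H|_{\ker\xi}\in\mathcal C,\qquad S(\xi,H)\ge\frac1{4C_1^2r^2}-C_2>0,$$
where $C_1$ and $C_2$ are independent of $\varphi$. This proves goodness under (4.1). Fix $\rho$.

To construct $\varphi$, start with $k=\varepsilon'\vartheta(r)r^{-1/4}$, where the cut-off $\vartheta\geq0$ equals 1 for $r\le\rho/2$ and vanishes near $[\rho,\infty)$. For small $\varepsilon'>0$, goodness on $\rho/2\le r\le\rho$ follows from (4) by openness. For $r\le\rho/2$ we have $\beta=\frac14$.

Choose $r_1<\rho/2$ with $k(r_1)\ge k_1$. Redefine $k$ smoothly on $(0,r_1]$ so that $\beta\in[\frac14,1]$ there and $\beta=1$ near 0. Then (4.1) holds on $(0,\rho/2]$. Near 0 the function $k$ is a positive multiple of $1/r$, so $\varphi(r)=\int_r^\infty k$ tends to infinity. This proves the claim.

*Step 4: truncating the neck.* For $v\in[0,\delta]$ and $\varepsilon<\kappa/2$, define
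$$F_v=M_\varepsilon\bigl(F^1-v\chi,\ F^1-\varphi(r)-\kappa\bigr)\quad\text{on }\operatorname{supp}\chi\setminus Y,$$
and $F_v=F^1-v\chi$ elsewhere. The two formulas agree where $v\chi<\kappa/2$ or $\varphi(r)>\delta$. Hence $F_v$ is smooth, $F_0=F^1$, and $F_v=F-v$ near $\Sigma$. Both arguments of $M_\varepsilon$ have positive derivative along $y\cdot\partial_y$, so $y\cdot\partial_yF_v>0$ on $\Omega\setminus Y$.

We claim that, for small $\varepsilon$, every $F_v$ is good on its zero set outside $\Sigma$. By (5) this holds where $v\chi<\kappa/2$, and by (4) it holds on $Y_0$ and wherever $\varphi(r)>\delta$ in $\operatorname{supp}\chi$.

A sequence of counterexamples with $\varepsilon_i\to0$ would therefore subconverge, together with its parameters $b$ and $v$, to a point $w\in\operatorname{supp}\chi\setminus Y$. At $w$ the larger of the two arguments is zero.

Each argument that vanishes at $w$ is good there. If $w\in T$, this follows from (4) and Step 3. If $w\notin T$, then $\varphi=0$ near $w$ and $F^1(w)=\min\{v\chi(w),\kappa\}$, so it follows from (5).

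Pass to a subsequence along which the weights in (2.1) converge to $s$. If $s\in\{0,1\}$, the argument with limiting weight 1 vanishes at $w$, and (G1) shows that the points are eventually good. If $0<s<1$, both arguments vanish at $w$ and $c_i\to\infty$. Then Lemma 4.1 and (G1) give the same conclusion. This contradiction proves the claim.

*Step 5: returning to the levels of $F$.* Let $F'$ run first through the functions $F^s$, with $v=0$, and then through the functions $F_v$. For $\lambda\in[0,1]$ put
$$\Phi_\lambda=(1-\lambda)(F-v)+\lambda F'.$$
The only critical points of $\Phi_\lambda$ in $\{|\Phi_\lambda|\le\delta\}$ lie in $\Sigma$, for the following reasons.

* On $\Omega\setminus Y$, its derivative along $y\cdot\partial_y$ is positive.
* On $Y$, it restricts to $u-\lambda v\chi$ plus a constant.
* Outside $\Omega$, it equals $F-(1-\lambda)v$.

In the last two cases we use the choice of $U$ and $\delta$. Near $\Sigma$, the function $\Phi_\lambda$ is independent of $\lambda$.

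Take a cut-off $\vartheta_0$ supported in $(-\delta,\delta)$ and equal to 1 near 0. The time-dependent vector field
$$-\vartheta_0(\Phi_\lambda)\,(\partial_\lambda\Phi_\lambda)\,\frac{\nabla\Phi_\lambda}{|\nabla\Phi_\lambda|^2}$$
extends smoothly by zero over the critical points. Its time-one flow $\Psi$ is the identity near $\Sigma$ and carries $\{F=v\}$ onto $\{F'=0\}$. It depends continuously on the parameters, and it is the identity when $F'=F$ and $v=0$. By (1) and Steps 2 and 4, $\Psi^*g$ is adapted at level $\tau+v$.

Including the homotopy of Step 1, we have obtained a path of metrics, parametrised by $\sigma\in[-1,\delta]$, that starts at the given metric and is adapted at level $\tau+\max\{\sigma,0\}$. By openness and compactness, each of these metrics is also adapted at all levels within some $\varepsilon_0\in(0,\delta)$ of its own. Reparametrise the path by an increasing homeomorphism $[0,\delta]\to[-1,\delta]$ that is the identity on $[\varepsilon_0,\delta]$. ∎

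### 4.3. Making all level sets psc

Choose $0<t_-<t_+<t'<1$ so that all critical values lie in $(t_-,t_+)$. Identify $f^{-1}[0,t_-]$ and $f^{-1}[t_+,1]$ with fibrewise collars. For $t\le t_-$, let $g_{b,t}$ be one fixed fibrewise metric equal to $g_0+df^2$ on the first collar.

Cover $B\times[t_-,t']$ by finitely many sets $U\times(t_0-\delta,t_0+\delta)$ from Lemma 4.2. Take a fine finite partition of unity $\{\lambda_j\}$ on $B$ and a large integer $N$. Starting with the constant function $t_-$, add the functions $\lambda_j(t'-t_-)/N$ one at a time, going through the list $N$ times. This gives continuous functions
$$t_-=\tau_0\le\tau_1\le\dots\le\tau_M=t'.$$
By the Lebesgue number lemma, Lemma 4.2 applies to each $\tau_i$ over the support of $\tau_{i+1}-\tau_i$, with $\tau_{i+1}-\tau_i\le\delta$. Stopping its path at $v=\tau_{i+1}(b)-\tau_i(b)$ extends the family from $\{t\le\tau_i\}$ to $\{t\le\tau_{i+1}\}$.

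We obtain a continuous family $g_{b,t}$, $t\le t'$, adapted at level $t$. By openness we may make it smooth in $(b,t)$ without changing it near $t=0$.

Define $g$ at a point $w\in E_b$ with $f(w)\le t'$ to be the value of $g_{b,f(w)}$ at $w$. This smooth fibrewise metric agrees with $g_{b,t}$ along the level $t$, so it is adapted at every level.

Let $\gamma_t$ be its level metrics in the upper collar. A convex interpolation, which does not change the $\gamma_t$, makes $g=\gamma_t+dt^2$ near $t'$. There, replace the path $\gamma_t$ by a smooth reparametrisation that is eventually constant, and extend it constantly to $t=1$.

Now $g$ is defined on all of $E$, restricts to $g_0$, is a product near the boundary, and is adapted at every level.

### 4.4. Stretching

Put $\bar g=g+\lambda^2df^2$. This is the metric of the graph of $\lambda f$ in $E_b\times\mathbb R$. Write $H=\nabla^2f$ and $s=(1+\lambda^2|df|^2)^{-1}$. At a regular point, put $\nu=\nabla f/|df|$. The graph has second fundamental form $\pm\lambda\sqrt s\,H$ and inverse metric $g^{-1}-(1-s)\nu\otimes\nu$. The Gauss equation gives
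$$\operatorname{scal}_{\bar g}=\operatorname{scal}_g-2(1-s)\operatorname{Ric}_g(\nu,\nu)+\lambda^2s\bigl[(1-s)Q(H|_{\nu^\perp})+sQ(H)\bigr].$$
At critical points the formula holds with $s=1$ and any unit vector $\nu$.

On a compact neighbourhood of the critical set, $H$ is strongly positive. Summing $Q(H|_{e_i^\perp})$ over an orthonormal eigenbasis gives $(d-2)Q(H)$, so $Q(H)>0$ there too. On this neighbourhood, therefore,
$$\operatorname{scal}_{\bar g}\ge\frac{c}{\lambda^{-2}+|df|^2}-C,$$
with $c,C>0$ independent of $\lambda$. This is positive on a fixed smaller neighbourhood for all large $\lambda$.

On the compact complement of that smaller neighbourhood, $\operatorname{scal}_{\bar g}$ converges uniformly to $S(df,H)>0$ as $\lambda\to\infty$. Hence $\bar g$ has psc for large $\lambda$. It induces the same level metrics as $g$, and it is a product near the boundary after rescaling the collar coordinate. This proves Theorem C. ∎

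## 5. Proofs of Theorem A and Corollary D

*Proof of Theorem A.* The spaces $\mathcal F_3(E_b)$ form a fibre bundle over $B$. By Theorem B with $q=2$, its fibre is weakly contractible, so it has a section. Since $\mathcal F_3$ is open in the convex space $\mathcal F_0$, we may take the section smooth. By (T1), we may also assume that its critical sets are finite. Theorem C now applies. ∎

*Proof of Corollary D.* For (1), apply Theorem A with $X_0=\emptyset$. For (2), apply it in both directions.

For (3), let $\phi_b$, $b\in S^k$, be a smooth family of diffeomorphisms of $X\times[0,1]$ that fix $X\times0$ pointwise, with $\phi_b$ the identity at the base point. The functions $f_b=\mathrm{pr}_{[0,1]}\circ\phi_b^{-1}$ have no critical points. By Theorem B and (T1), they extend to a smooth family in $\mathcal F_3$ over $D^{k+1}$ with finite critical sets.

Apply Theorem C with the constant incoming metric $g$, and let $h_b$, $b\in D^{k+1}$, be the outgoing metrics. For $b\in S^k$, pull back the level metrics by $\phi_b|_{X\times t}$. This gives a homotopy, through psc metrics, from the constant family $g$ to the family
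$$b\mapsto(\phi_b|_{X\times1})^*h_b.$$
At the base point it shows that $h_b$ is isotopic to $g$. Since $h$ extends over the disc, $h|_{S^k}$ is therefore homotopic to the constant family $g$. Hence $b\mapsto(\phi_b|_{X\times1})^*g$ is null-homotopic. ∎

## References

[BH] C. Bär and B. Hanke, *Local flexibility for open partial differential relations*, Comm. Pure Appl. Math. 75 (2022).

[BHSW] B. Botvinnik, B. Hanke, T. Schick and M. Walsh, *Homotopy groups of the moduli space of metrics of positive scalar curvature*, Geom. Topol. 14 (2010); arXiv:0907.5188.

[BW] B. Botvinnik and T. Watanabe, *Families of diffeomorphisms and concordances detected by trivalent graphs*, arXiv:2201.11373.

[ERW] J. Ebert and O. Randal-Williams, *The positive scalar curvature cobordism category*, Duke Math. J. 171 (2022); arXiv:1904.12951.

[F] G. Frenck, *The action of the mapping class group on metrics of positive scalar curvature*, Math. Ann. 382 (2022); arXiv:1912.08613.

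[Ga] P. Gajer, *Riemannian metrics of positive scalar curvature on compact manifolds with boundary*, Ann. Global Anal. Geom. 5 (1987).

[GL] M. Gromov and H. B. Lawson, *The classification of simply connected manifolds of positive scalar curvature*, Ann. of Math. 111 (1980).

[GRW] S. Galatius and O. Randal-Williams, *Stable moduli spaces of high-dimensional manifolds*, Acta Math. 212 (2014).

[HSS] B. Hanke, T. Schick and W. Steimle, *The space of metrics of positive scalar curvature*, Publ. Math. IHÉS 120 (2014); arXiv:1212.0068.

[I] K. Igusa, *The stability theorem for smooth pseudoisotopies*, K-Theory 2 (1988).

[SY] R. Schoen and S.-T. Yau, *On the structure of manifolds with positive scalar curvature*, Manuscripta Math. 28 (1979).

[T] J.-C. Tougeron, *Idéaux de fonctions différentiables*, Ergebnisse der Mathematik 71, Springer, 1972.

[W] M. Walsh, *Metrics of positive scalar curvature and generalised Morse functions, part II*, Trans. Amer. Math. Soc. 366 (2014); arXiv:0910.2114.
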